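\documentclass[11pt]{amsart}
\usepackage[hmargin=32mm, vmargin=27mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{xspace}
\usepackage[colorlinks]{hyperref}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{conj*}{Diameter Rigidity Conjecture}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\newtheorem{remark}[prop]{Remark}
\newtheorem{question}[prop]{Question}
\theoremstyle{remark}
\newtheorem{example}[prop]{Example}
\numberwithin{equation}{section}
\newcommand{\sepa}{\medskip\begin{center}$\ast$\end{center}\medskip}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\se}{\subseteq}
\newcommand{\bd}{\partial}
\newcommand{\cat}{{\upshape CAT(0)}\xspace}

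\begin{document}
\title[Diameter rigidity for cube complexes]{Diameter rigidity for cube complexes:\\ groups with full limit set}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
The Diameter Rigidity Conjecture of Ballmann and Buyalo is proved for finite-dimensional \cat cube complexes. The group is only required to have full limit set; it may fix points at infinity and need not be discrete or cocompact. The result is deduced from a splitting theorem near infinity in which no group appears. The conjecture for arbitrary \cat spaces is not settled here.
\end{abstract}
\maketitle

\section{Introduction}
There are two familiar reasons for which every geodesic line of a non-positively curved space might bound a flat half-plane. The space can be a product, or it can be a symmetric space or Euclidean building of higher rank. Rank rigidity is the principle that no other reason exists once the space has enough isometries. For Hadamard manifolds with a quotient of finite volume, this is due to W.~Ballmann~\cite{Ballmann85}, Burns--Spatzier~\cite{Burns-Spatzier} and Eberlein--Heber~\cite{Eberlein-Heber}.

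\smallskip

How many isometries are enough? A group $\Gamma$ of isometries of a proper \cat space $X$ has \textbf{full limit set} if every point of the visual boundary $\bd X$ is an accumulation point of some (equivalently, any) $\Gamma$-orbit in $X$. Ballmann and Buyalo~\cite{Ballmann-Buyalo} proposed that this weak condition should suffice. We quote their conjecture in the form given by S.~Stadler in~\cite[\S\,1.1]{StadlerI}.

\begin{conj*}
Let $X$ be a proper geodesically complete \cat space whose Tits boundary has diameter~$\pi$. If some group of isometries of $X$ has full limit set, then $X$ is a non-trivial product, or a symmetric space or Euclidean building of rank at least two.
\end{conj*}

The condition on the diameter says precisely that every line bounds a flat half-plane~\cite[II.9.21]{Bridson-Haefliger}. The closest earlier results ask considerably more of the group.

\begin{itemize}
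\item[---] Cavallucci, Lytchak and Stadler~\cite{CLS} have recently proved the conjecture for \emph{properly discontinuous cocompact} actions; see~\cite{CLS-infinity} for a version without geodesic completeness. Their theorem was preceded by the work of Ballmann--Brin on polyhedra of low dimension~\cite{BB95,BB00} and of Stadler on spaces with periodic flats~\cite{StadlerI,StadlerII}.

\item[---] For finite-dimensional \cat cube complexes, Caprace and Sageev~\cite{Caprace-Sageev} proved rank rigidity for all essential actions \emph{without fixed point at infinity}.
\end{itemize}

Neither hypothesis follows from having full limit set. The stabiliser of an end in a regular tree already has full limit set. In the presence of a fixed point at infinity, the flipping of half-spaces on which~\cite{Caprace-Sageev} relies is no longer available.

\smallskip

We have not been able to decide the conjecture in its full generality. The purpose of this article is to prove it for finite-dimensional cube complexes, with no further assumption on the group.

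\sepa

\noindent\textbf{Diameter rigidity.}
Cube complexes are always endowed with their usual \cat metric and assumed not to be reduced to a point. A \textbf{flat strip} is a convex subset isometric to $\RR\times[0,\delta]$ with $\delta>0$.

\begin{thm}\label{thm:main}
Let $X$ be a proper geodesically complete \cat cube complex of finite dimension and let $\Gamma$ be a group of isometries of $X$ with full limit set. Then exactly one of the following holds.
\begin{enumerate}
\item Some geodesic line of $X$ bounds no flat strip.
\item $X$ is a non-trivial metric product.
\end{enumerate}
In particular, if the Tits boundary of $X$ has diameter~$\pi$, then $X$ is a product.

If $\Gamma$ acts by cubical automorphisms, then in case~{\upshape(2)} the space $X$ is a product of two cube complexes.
\end{thm}

It follows that the number of irreducible factors can be read off from the flats.

\begin{cor}\label{cor:rank}
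Let $X$ be as in Theorem~\ref{thm:main} and assume that its group of cubical automorphisms has full limit set. Let $X=X_1\times\cdots\times X_k$ be its decomposition into irreducible cube complexes.

Then every line of $X$ lies in a $k$-flat, and there is a line whose parallel set is a $k$-flat.
\end{cor}

\sepa

\noindent\textbf{Splitting near infinity.}
Some hypothesis on the isometry group is unavoidable: there are irreducible three-dimensional cube complexes in which every line bounds a flat half-plane (Example~\ref{ex:hemi}). It turns out that such a complex must nevertheless be a product in a whole neighbourhood of some point at infinity. This statement, which involves no group, is the heart of the matter. We write $\overline X=X\sqcup\bd X$ for the visual compactification.

\begin{thm}\label{thm:infinity}
Let $X$ be a proper geodesically complete \cat cube complex of finite dimension in which every line bounds a flat strip.

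Then there are a closed convex subset $M\se X$ which is a non-trivial product $Y\times Z$, a point $\xi\in\bd X$ and a neighbourhood $U$ of $\xi$ in $\overline X$ such that $U\cap X\se M$.
\end{thm}

\begin{remark}
Finite dimension is only used in Lemma~\ref{lem:extremal}. All three statements hold, with the same proofs, as soon as $X$ has no infinite family of pairwise crossing hyperplanes.
\end{remark}

The proof does not look for isometries or for strongly separated hyperplanes. Instead, we study how the velocity of a geodesic is shared between the hyperplanes that it crosses. Call the geodesic \emph{indecomposable} if no non-empty proper subfamily of these hyperplanes carries a constant share. A flat strip along an indecomposable line forces some hyperplane to cross all the hyperplanes of the line. We then choose an indecomposable segment for which no such transverse hyperplane can be absorbed into another indecomposable segment. The transverse hyperplanes provide the factor $Y$, and a perturbation argument shows that the product region which they determine is open around the end of the segment and around all its extensions.

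\tableofcontents

\section{Coordinates on cube complexes}
Throughout the article, $X$ is a proper (that is, locally finite) \cat cube complex and $\cH$ is its set of hyperplanes.

\subsection{Standard facts}
The carrier $N(h)$ of a hyperplane $h$ is a convex subcomplex isometric to $h\times[0,1]$. The second projection extends to a continuous function $X\to[0,1]$ which is locally constant outside $N(h)$. We denote it by $p\mapsto p_h$ and call it the \textbf{$h$-coordinate}. The \textbf{open carrier} is $N^\circ(h)=\{p : 0<p_h<1\}$. Describing geodesics by such coordinates is customary in the algorithmic literature, see~\cite{AOS}.

We shall use the following classical facts, for which we refer to~\cite{Sageev,Roller} and~\cite[\S\,2]{Caprace-Sageev}. No hyperplane is considered to cross itself.

\begin{itemize}
\item[(C1)] The pre-image of any interval under a coordinate is convex. Thus coordinates are monotone along geodesics. The $h$-coordinate is affine along geodesics contained in $N(h)$.

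\item[(C2)] A geodesic segment is a finite concatenation of linear segments, each lying in a cube. The squared speed of such a piecewise linear path is the sum of the squared derivatives of its coordinates.

\item[(C3)] Two distinct hyperplanes $h,k$ cross if and only if their open carriers meet. In that case the pair $(p_h,p_k)$ takes all values in $[0,1]^2$. Otherwise, the $k$-coordinate is constant on $N(h)$.

\item[(C4)] Two points of $X$ differ in finitely many coordinates, and a point is determined by its coordinates. Conversely, let $a\in[0,1]^\cH$ differ in finitely many places from the coordinates of a point of $X$. Then $a$ is the family of coordinates of a point of $X$ provided that for all $h\neq k$ there is $p\in X$ with $(p_h,p_k)=(a_h,a_k)$.
\end{itemize}

(The last assertion is Sageev--Roller duality, applied to all the ways of rounding to $0$ or $1$ those $a_h$ that lie strictly in between.)

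\subsection{Product regions}
Given $x\in X$ and $\cA\se\cH$, we set
$$X(x,\cA)\ =\ \big\{p\in X : p_h=x_h \text{ for all } h\notin\cA\big\}.$$
This set is closed, and it is convex by~(C1).

\begin{lem}\label{lem:product}
Suppose that every element of $\cA\se\cH$ crosses every element of $\cB\se\cH$. Then separating the $\cA$-coordinates from the $\cB$-coordinates defines an isometry
$$X(x,\cA\cup\cB)\ \cong\ X(x,\cA)\times X(x,\cB).$$
\end{lem}

\begin{proof}
By~(C3), no condition in~(C4) relates an $\cA$-coordinate to a $\cB$-coordinate. The map is therefore well defined and bijective. It matches piecewise linear paths with pairs of piecewise linear paths, and squared speeds add up by~(C2). Since the three sets are convex, it is an isometry.
\end{proof}

All geodesics will be non-constant. For a geodesic $c$, let $H(c)$ be the set of hyperplanes whose coordinate is not constant along $c$. If $c$ is a segment, then by~(C1) this is the finite set of coordinates in which its endpoints differ. We define the set of \textbf{transverse hyperplanes} by
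$$T(c)\ =\ \big\{t\in\cH : t \text{ crosses every element of } H(c)\big\}.$$

Suppose that $c$ starts at $x$. It then lies in $X(x,H(c))$. Applying Lemma~\ref{lem:product} to $H(c)$ and $T(c)$, we find for each $x'\in X(x,T(c))$ a geodesic starting at $x'$ which has the same $H(c)$-coordinates as $c$ and whose other coordinates are constant. We call it the \textbf{translate} of $c$ to $x'$.

\begin{lem}\label{lem:reach}
Let $c$ be a segment starting at $x$ and let $t\in T(c)$. Then the $t$-coordinate is not constant on $X(x,T(c))$.
\end{lem}

\begin{proof}
Pick $r\in N(t)$ with $r_t\neq x_t$. Define $q_h=x_h$ if $h$ crosses $t$, and $q_h=r_h$ otherwise; in particular $q_t=r_t$. We check that this defines a point $q\in X$. The only pairs for which~(C4) is not obvious consist of a hyperplane $k$ crossing $t$ and a hyperplane $l\neq t$ not crossing $t$. On $N(t)$, the $k$-coordinate takes all values whilst the $l$-coordinate is constantly $r_l$. Thus the condition holds for these pairs too.

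It remains to see that $q\in X(x,T(c))$. Let $l\neq t$ satisfy $q_l\neq x_l$. Then $l$ does not cross $t$, so that $l\notin H(c)$. For any $h\in H(c)$, the carrier $N(h)$ meets both $c$ and $N(t)$. Hence the $l$-coordinate takes the two values $x_l$ and $q_l$ on $N(h)$, and $l$ crosses $h$ by~(C3). This shows $l\in T(c)$.
\end{proof}

\section{Indecomposable geodesics}
\subsection{Weights}
Let $c$ be a geodesic parametrised by arc length and denote its coordinates by $c_h$. The \textbf{weight} of a set $K\se\cH$ along $c$ is the function
$$w_K\ =\ \sum_{h\in K}(c_h')^2.$$
It is defined and locally constant outside a discrete set of times, which we shall ignore. We have $w_\cH=1$, and $w_K$ vanishes identically if and only if $K\cap H(c)=\varnothing$.

\begin{defn*}
The geodesic $c$ is \textbf{indecomposable} if $\varnothing$ and $H(c)$ are the only subsets of $H(c)$ with constant weight.
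\end{defn*}

An edge of $X$ is indecomposable, and so is every translate of an indecomposable geodesic. The notion is inherited upwards:

\begin{lem}\label{lem:extension}
A geodesic containing an indecomposable segment is indecomposable.
\end{lem}

\begin{proof}
A constant weight must equal $0$ or $1$ on that segment, and hence everywhere.
\end{proof}

\subsection{Flat strips}
This is the only place where flatness is used.

\begin{prop}\label{prop:strip}
If an indecomposable line $c$ bounds a flat strip, then $T(c)\neq\varnothing$.
\end{prop}

\begin{proof}
Identify the strip with $E=\RR\times[0,\delta]\se\RR^2$ in such a way that $c(r)=(r,0)$.

We first describe the coordinates on $E$. For $h\in\cH$, the set $E_h=E\cap N^\circ(h)$ is convex and open in $E$. If it is empty, then the $h$-coordinate is constant on $E$ and we set $g_h=0$. Otherwise, by~(C1), the $h$-coordinate agrees on $E_h$ with an affine function $\ell_h:\RR^2\to\RR$; we let $g_h$ be its gradient. The set $E_h$ is open and closed in the convex set $E\cap\{0<\ell_h<1\}$ and therefore coincides with it. It follows that the $h$-coordinate on $E$ is the truncation of $\ell_h$ to $[0,1]$. In particular, $h\in H(c)$ if and only if $g_h$ has a non-zero horizontal component.

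The lines $\{\ell_h=0\}$ and $\{\ell_h=1\}$, for $g_h\neq 0$, form a locally finite arrangement in $E$. Let $p$ be an interior point of $E$ lying on none of them. Applying~(C2) to short segments through $p$, we find
$$\sum_{h\,:\ p\in E_h}\langle g_h,u\rangle^2\ =\ |u|^2 \kern10mm\forall\,u\in\RR^2.$$
For a one-dimensional subspace $L\se\RR^2$, let $P_L$ be the orthogonal projection to $L$ and let $m_L(p)$ be the sum of $|g_h|^2$ over all $h$ such that $p\in E_h$ and $g_h\in L$. The above identity reads
\begin{equation}\label{eq:frame}
\sum_L m_L(p)\,P_L\ =\ \mathrm{Id}.
\end{equation}

\smallskip\noindent
\emph{We claim that $m_L(p)$ does not depend on $p$.}

\smallskip
Indeed, suppose that $p$ moves across a single line of the arrangement and let $L_0$ be the direction normal to that line. None of the numbers $m_L(p)$ with $L\neq L_0$ changes. By~\eqref{eq:frame}, neither does $m_{L_0}(p)$. The claim follows since any two cells of the arrangement are joined by a sequence of such moves.

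\smallskip
Assume now that $L$ is not vertical, let $\theta$ be its angle with the horizontal axis and put $K_L=\{h\in H(c): g_h\in L\}$. Comparing a generic point of $c$ with the points just above it, we see that $K_L$ has constant weight $m_L\cos^2\theta$ along $c$. If $m_L>0$, then $K_L=H(c)$ because $c$ is indecomposable. Consequently, $m_L>0$ holds for at most one non-vertical $L$.

Since the identity has rank two, \eqref{eq:frame} provides a hyperplane $t$ such that $g_t$ is vertical and non-zero. Then $E_t$ contains a horizontal line. This line meets $E_h$ for every $h\in H(c)$, whence $t\in T(c)$ by~(C3).
\end{proof}

\subsection{Perturbations}
Indecomposability is not an open condition, as one sees by tilting an edge into an adjacent square. However, it can only fail on account of newly crossed hyperplanes.

\begin{prop}\label{prop:perturb}
Let $c$ be an indecomposable segment and let $c'$ be a segment whose endpoints are sufficiently close to those of $c$. Then $H(c)\se H(c')$, and one of the following holds.
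\begin{enumerate}
\item $c'$ is indecomposable.
\item Some non-empty set $K\se H(c')\setminus H(c)$ has constant weight along $c'$.
\end{enumerate}
\end{prop}

\begin{proof}
The inclusion follows from the continuity of the coordinates. Suppose for a contradiction that $c_n$ is a sequence of segments satisfying neither~(1) nor~(2), with endpoints converging to those of $c$. Then $c_n\to c$ uniformly.

As $X$ is locally finite, we can extract a subsequence such that $H(c_n)$ is a fixed finite set $H$ and such that a fixed non-empty proper subset $K$ of $H$ has constant weight $a_n$ along $c_n$. We can also assume that $a_n$ converges to some $a$.

The $K$-coordinates of $c_n$ define a $\sqrt{a_n}$-Lipschitz path in the Euclidean space $\RR^K$, and the remaining coordinates define a $\sqrt{1-a_n}$-Lipschitz path in $\RR^{H\setminus K}$. In the limit, we obtain
$$w_K\leq a\kern10mm\text{and}\kern10mm w_{H\setminus K}\leq 1-a$$
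along $c$. These two weights add up to one, so that $w_K=a$ is constant. Therefore $K\cap H(c)$ is either empty or equal to $H(c)$. Accordingly, $K$ or $H\setminus K$ shows that $c_n$ satisfies~(2), a contradiction.
\end{proof}

\section{Splitting near infinity}\label{sec:infinity}
In this section, $X$ satisfies the assumptions of Theorem~\ref{thm:infinity}.

\subsection{An extremal segment}

\begin{lem}\label{lem:extremal}
There is an indecomposable segment $s$ with the following property: every indecomposable segment $c$ with $H(c)\supseteq H(s)$ satisfies $H(c)\cap T(s)=\varnothing$.
\end{lem}

\begin{proof}
Otherwise, starting from an edge, we construct indecomposable segments $s_n$ and hyperplanes $t_n$ such that
$$H(s_n)\se H(s_{n+1})\kern10mm\text{and}\kern10mm t_n\in H(s_{n+1})\cap T(s_n).$$
For $m>n$ we have $t_n\in H(s_m)$ and $t_m\in T(s_m)$. The $t_n$ thus cross pairwise, which is impossible in finite dimension.
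\end{proof}

We fix such a segment $s=[o,y]$. Let $\cY=T(s)$ and let $\cZ$ be the set of hyperplanes crossing every element of $\cY$. By Lemma~\ref{lem:product}, we have a splitting
$$M\ :=\ X(o,\cY\cup\cZ)\ \cong\ Y\times Z,\kern10mm\text{where } Y=X(o,\cY),\ \ Z=X(o,\cZ).$$
For $p\in M$, we write $p_Y\in Y$ and $p_Z\in Z$ for its two components, viewed as points of $X$.

\begin{lem}\label{lem:nontrivial}
Neither $Y$ nor $Z$ is reduced to a point.
\end{lem}

\begin{proof}
Since $H(s)\se\cZ$, the factor $Z$ contains $s$. Extend $s$ to a line $c$. This line bounds a flat strip by assumption and is indecomposable by Lemma~\ref{lem:extension}. Proposition~\ref{prop:strip} yields $\varnothing\neq T(c)\se\cY$, and we conclude by Lemma~\ref{lem:reach}.
\end{proof}

Let us call a segment $c$ \textbf{admissible} if it starts in $Y$, is indecomposable and satisfies $H(c)\supseteq H(s)$. In particular $s$ is admissible. For every admissible $c$ we have $T(c)\se\cY$ and, by the choice of $s$, also $H(c)\cap\cY=\varnothing$.

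\begin{prop}\label{prop:admissible}
If $c$ is admissible, then $T(c)=\cY$. In particular $H(c)\se\cZ$ and $c$ lies in $M$.
\end{prop}

\begin{proof}
Let $x\in Y$ be the initial point of $c$ and suppose that $T(c)\neq\cY$. By Lemma~\ref{lem:reach} applied to $s$, no $\cY$-coordinate is constant on $Y$. Hence the closed convex set $Y'=X(x,T(c))$ is a proper subset of $Y$.

Follow a geodesic from $x$ to a point of $Y\setminus Y'$ and let $x'$ be its last point in $Y'$. The points immediately after $x'$ lie with $x'$ in a common cube and differ from $x'$ in some coordinate $t\in\cY\setminus T(c)$. Thus there are points $x''\neq x'$ in that cube, arbitrarily close to $x'$, which differ from $x'$ in the $t$-coordinate only.

Let $c'=[x',p']$ be the translate of $c$ to $x'$ and let $c''=[x'',p']$. The segment $c'$ is indecomposable and $H(c')=H(c)$ does not contain $t$. Therefore
$$H(c'')\ =\ H(c)\sqcup\{t\}.$$
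This set contains $H(s)$ and meets $T(s)$, so that $c''$ is not indecomposable by the choice of $s$. If $x''$ is close enough to $x'$, then Proposition~\ref{prop:perturb} shows that $\{t\}$ has constant weight along $c''$. This weight is positive. Hence the $t$-coordinate is strictly monotone and the interior of $c''$ lies in $N^\circ(t)$.

On the other hand, the interior of $c''$ meets $N^\circ(h)$ for every $h\in H(c)$. It follows from~(C3) that $t\in T(c)$, which is absurd.
\end{proof}

\subsection{Openness of the product region}

\begin{prop}\label{prop:open}
Let $c=[x,p]$ be admissible. Then every point $q\in X$ sufficiently close to $p$ belongs to $M$, and the segment $[q_Y,q]$ is admissible.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:admissible}, we have $p\in M$ and $p_Y=x$. We take $q$ so close to $p$ that both lie in a common cube and that
\begin{equation}\label{eq:close}
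q_k\neq p_k\ \Longrightarrow\ 0<q_k<1\kern10mm\forall\,k\in\cH.
\end{equation}
This is possible because only finitely many coordinates of $p$ lie strictly between $0$ and $1$.

Let $p'$ be the point of that cube which has the $\cY$-coordinates of $q$ and all other coordinates of $p$. Then $p'\in M$. Set $x'=p'_Y$ and $c'=[x',q]$. We have $d(x,x')=d(p,p')\leq d(p,q)$, so that Proposition~\ref{prop:perturb} applies to $c$ and $c'$ when $q$ is close enough to $p$. Moreover, $H(c')\cap\cY=\varnothing$ by construction.

\smallskip\noindent
\emph{We claim that $c'$ is indecomposable.}

\smallskip
If not, a non-empty set $K\se H(c')\setminus H(c)$ has constant positive weight along $c'$. Some $k\in K$ must then have non-constant coordinate on the first linear piece of $c'$. Since $k\notin\cY\cup H(c)$, we have $x'_k=x_k=p_k$. Thus the $k$-coordinate leaves the value $p_k$ immediately and moves monotonically to $q_k$. In view of~\eqref{eq:close}, the interior of $c'$ lies in $N^\circ(k)$. As $H(c)\se H(c')$, we deduce that $k$ crosses every element of $H(c)$. In other words $k\in T(c)=\cY$, a contradiction.

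\smallskip
The segment $c'$ is therefore admissible. By Proposition~\ref{prop:admissible}, it lies in $M$. Hence $q\in M$ and $q_Y=x'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:infinity}]
Apply Proposition~\ref{prop:open} to $s=[o,y]$. We obtain an open ball $B\se M$ centred at $y$ such that $[q_Y,q]$ is admissible for all $q\in B$.

\smallskip\noindent
\emph{We claim that $M$ contains every $z\in X$ such that $[o,z]$ meets $B$.}

\smallskip
Choose $q\in[o,z]\cap B$ and let $p$ be the last point of $[o,z]$ in the closed convex set $M$. Then $q\in[o,p]\se Y\times Z$, and projecting to $Z$ gives $q_Z\in[o,p_Z]$. Consequently, the segment
$$[p_Y,p]\ =\ \{p_Y\}\times[o,p_Z]$$
contains a translate of $[q_Y,q]=\{q_Y\}\times[o,q_Z]$. It is thus admissible by Lemma~\ref{lem:extension}. Now Proposition~\ref{prop:open} shows that $M$ is a neighbourhood of $p$. This forces $p=z$ and proves the claim.

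\smallskip
Extend $s$ beyond $y$ to a ray and let $\xi$ be its endpoint. By definition of the cone topology, the set $U$ of all $z\in\overline X$ such that the geodesic from $o$ to $z$ meets $B$ is a neighbourhood of $\xi$. We have $U\cap X\se M$, and the splitting $M=Y\times Z$ is non-trivial by Lemma~\ref{lem:nontrivial}.
\end{proof}

\section{Groups with full limit set}
\subsection{From infinity to the whole space}
The role of the group is confined to transporting the splitting of $M$ back to a base point.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $X$ is a non-trivial product, then both factors are geodesically complete and every line lies in a $2$-flat. The two cases thus exclude each other. Assume that~(1) fails and retain the notation of Section~\ref{sec:infinity}.

Fix a vertex $v$ and choose $g_n\in\Gamma$ with $g_nv\to\xi$. Any sequence at bounded distance from $(g_nv)$ also converges to $\xi$. Hence, for each $R$, the ball of radius $R$ around $g_nv$ lies in $U$ for large $n$. In other words, every bounded subset of $X$ is eventually contained in $M_n=g_n^{-1}M$.

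Let $a_n,b_n:M_n\to M_n$ be the projections to the two factors of $M_n$ passing through $v$. These maps are $1$-Lipschitz, fix $v$ and satisfy
$$d(p,q)^2\ =\ d(a_np,a_nq)^2+d(b_np,b_nq)^2\kern10mm\forall\,p,q\in M_n.$$
By Arzel\`a--Ascoli, we can assume that they converge uniformly on bounded sets to maps $a,b:X\to X$. Then $(a,b):X\to a(X)\times b(X)$ is an isometric embedding.

To see that it is onto, let $p,q\in X$. For large $n$ there is $r_n\in M_n$ with $a_nr_n=a_np$ and $b_nr_n=b_nq$. Since $d(v,r_n)\leq d(v,p)+d(v,q)$, the sequence $(r_n)$ has an accumulation point, and this point maps to $(ap,bq)$.

Finally, $Y$ and $Z$ are geodesic spaces not reduced to a point. There is therefore $\delta>0$, independent of $n$, such that both $a_n$ and $b_n$ fix a point at distance $\delta$ from $v$. Thus neither $a$ nor $b$ is constant, and~(2) holds.

\medskip

Suppose now that $\Gamma$ acts by cubical automorphisms. Given $h\in\cH$, the coordinate of $g_nh$ is non-constant on $M$ for large $n$, so that $g_nh\in\cY\sqcup\cZ$. Since $\cH$ is countable, a diagonal extraction yields a partition $\cH=\cH_1\sqcup\cH_2$ such that eventually $g_nh\in\cY$ if $h\in\cH_1$, and eventually $g_nh\in\cZ$ if $h\in\cH_2$. Every element of $\cH_1$ crosses every element of $\cH_2$.

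Moving slightly away from the vertex $g_nv$ along either factor of $M$, we see that $g_nv$ lies on an edge dual to an element of $\cY$ and on an edge dual to an element of $\cZ$. As $v$ lies on finitely many edges, both $\cH_1$ and $\cH_2$ are non-empty. By Lemma~\ref{lem:product}, the complex $X$ is the product of the subcomplexes $X(v,\cH_1)$ and $X(v,\cH_2)$, neither of which is a point.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rank}]
The irreducible factors correspond to the connected components of the graph on $\cH$ in which two hyperplanes are adjacent when they do not cross; compare~\cite[\S\,2.5]{Caprace-Sageev}. They are permuted by the automorphism group, so that a finite index subgroup $\Gamma_0$ preserves each of them. This subgroup still has full limit set in $\bd X$.

If a sequence in $X$ converges to a point of $\bd X_i\se\bd X$, then its projection to $X_i$ converges to the same point. Thus $\Gamma_0$ has full limit set in each $\bd X_i$. Since $X_i$ is geodesically complete and irreducible, Theorem~\ref{thm:main} provides a line $c_i\se X_i$ bounding no flat strip. By the flat strip theorem~\cite[II.2.13]{Bridson-Haefliger}, no other line of $X_i$ is parallel to $c_i$. The parallel set of the diagonal line of $c_1\times\cdots\times c_k$ is therefore exactly this $k$-flat.

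For the first assertion, observe that any line of $X$ projects in each $X_i$ to a line or to a point. It is hence contained in a product of $k$ lines.
\end{proof}

\subsection{An irreducible example}
The following complex shows that the hypothesis on the limit set cannot be removed from Theorem~\ref{thm:main}. It is the Euclidean cone over one of the \emph{hemispherexes} of Ballmann--Brin~\cite{BB99}; see also~\cite{BB00}.

\begin{example}\label{ex:hemi}
Let $X$ be obtained from $\RR^3$ by gluing a half-space $E_i$ along each of the three coordinate planes, with the standard cubulations. This is a proper geodesically complete \cat cube complex.

The hyperplanes of $E_i$ parallel to its boundary do not cross those of $E_j$ parallel to the boundary of $E_j$. Nor do they cross the hyperplanes of $X$ orthogonal to the $i$th coordinate axis, where $E_i$ is glued along the plane orthogonal to that axis. Thus the non-crossing graph on $\cH$ is connected, and $X$ is an irreducible cube complex.

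On the other hand, a geodesic which enters the interior of some $E_i$ never leaves it. Every line is therefore contained in the union of $\RR^3$ with two of the half-spaces. That union is convex, geodesically complete and splits off a Euclidean line. It follows that every line of $X$ lies in a $2$-flat.
\end{example}

\section{Two questions}
A locally finite cube complex can contain infinitely many pairwise crossing hyperplanes, in which case the extremal segment of Lemma~\ref{lem:extremal} is not guaranteed to exist.

\begin{question}
Does Theorem~\ref{thm:main} hold for all proper geodesically complete \cat cube complexes?
\end{question}

The first part of the proof of Theorem~\ref{thm:main} makes no use of cubes: a proper \cat space whose isometry group has full limit set splits as soon as a neighbourhood of one point at infinity is contained in a convex product. This suggests a group-free approach to the remaining cases of the conjecture.

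\begin{question}
Let $X$ be a proper geodesically complete \cat space of finite dimension whose Tits boundary has diameter~$\pi$. Does some point of $\bd X$ have a neighbourhood whose trace on $X$ lies in a convex subset that is a non-trivial product, or is isometric to a convex subset of a symmetric space or Euclidean building of higher rank?
\end{question}

\end{document}
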